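\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\dot H^1}
\newcommand{\K}{\mathcal K}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\introheading}[1]{\par\smallskip\textbf{#1}\enspace\ignorespaces}
\title{The sharp scattering criterion for the three-dimensional focusing energy-critical generalized Hartree equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A solution of the three-dimensional focusing energy-critical generalized
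Hartree equation is shown to scatter whenever its potential energy, or its
kinetic energy, stays asymptotically below that of the ground state. Nothing is
assumed about its total energy, symmetry or mass. The result covers
$0<\alpha<3$ and the quintic Schr\"odinger equation. At the kinetic threshold
itself, every nonscattering solution is radial and converges exponentially to a
ground state. The main step proves that long time averages of the stress tensor
of a compact trajectory are asymptotically positive semidefinite.
\end{abstract}
\tableofcontents

\section{Introduction}

A Hartree equation describes a wave that moves in the potential created by its
own density. When this potential is attractive, it can balance dispersion and
hold the wave in a stationary state. At the energy-critical power the balance
looks the same at every length scale, and the ground state is the smallest
configuration that achieves it. One therefore expects that a wave can avoid
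dispersing only by concentrating as much as the ground state does. We prove
this in three dimensions.

Let $0\le\alpha<3$ and $p=3+\alpha$. Let $I_\alpha$ be the kernel of
$(-\Delta)^{-\alpha/2}$ on $\R^3$, so that $I_\alpha=c_\alpha|x|^{\alpha-3}$ for
$\alpha>0$ and $I_0=\delta_0$. We study
\begin{equation}\label{eq}
 i\partial_tu+\Delta u+F(u)=0,\qquad F(u)=(I_\alpha*|u|^p)|u|^{p-2}u,
\end{equation}
with data in $\X=\X(\R^3)$. For $\alpha=0$ this is the focusing quintic
nonlinear Schr\"odinger equation (NLS).

\introheading{The ground-state threshold.}
The kinetic, potential and total energies are
\[
 A(f)=\int|\nabla f|^2,\qquad D(f)=\int(I_\alpha*|f|^p)|f|^p,\qquad
 E(f)=\frac{A(f)}2-\frac{D(f)}{2p}.
\]
They are unchanged by $f\mapsto f_{r,x}=r^{-1/2}f((\cdot-x)/r)$. Let $W$ be the
positive multiple of $(1+|x|^2)^{-1/2}$ solving $-\Delta W=F(W)$, and put
$G=A(W)=D(W)$. We call the functions $e^{i\theta}W_{r,x}$ \emph{ground states}.
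The sharp Sobolev and Hardy--Littlewood--Sobolev (HLS) inequalities
\cite{Lieb} give
\begin{equation}\label{sharp}
 D(f)\le G^{1-p}A(f)^p,
\end{equation}
with equality only for multiples of ground states. A solution with maximal
lifespan $(T_-,T_+)$ \emph{scatters forward} if $T_+=\infty$ and
$e^{-it\Delta}u(t)$ converges in $\X$ as $t\to\infty$.

\begin{theorem}[Sharp scattering criterion]\label{main}
Let $0\le\alpha<3$ and let $u$ be a maximal $\X$ solution of \eqref{eq}. If
\begin{equation}\label{crit}
 \limsup_{t\uparrow T_+}D(u(t))<D(W),
\end{equation}
then $u$ scatters forward. In particular it does so if
$\limsup_{t\uparrow T_+}A(u(t))<A(W)$. Moreover, for $b<G$ and $E_0<\infty$,
every solution with $E(u)\le E_0$ and $D(u(t))\le b$ on an interval $I$ satisfies
$\int_I\int|u|^{10}\,dx\,dt\le C(\alpha,b,E_0)$.
\end{theorem}

Scattering forces $D(u(t))\to0$, so \eqref{crit} is also necessary. The solution
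$W$ shows that neither constant can be increased. The second theorem treats
equality in the kinetic condition.

\begin{theorem}[The kinetic endpoint]\label{endpoint}
Suppose that $\limsup_{t\uparrow T_+}A(u(t))\le A(W)$ and that $u$ does not
scatter forward. Then $T_+=\infty$, $E(u)=E(W)$, and $u(t)$ converges
exponentially in $\X$ to a ground state as $t\to\infty$. The solution is radial
about the center of that ground state. If $A(u(t))<A(W)$ at some time, then $u$
scatters backward.
\end{theorem}

\begin{corollary}[The closed subthreshold region]\label{cor}
If $E(u_0)\le E(W)$ and $A(u_0)\le A(W)$, the solution is global. It scatters in
both directions, or is a ground state, or is radial about a point, converges
exponentially to a ground state in one direction and scatters in the other.
\end{corollary}

By the radial classifications \cite{DM,LLTX}, a solution of the last kind is the
special solution $W^-$, up to symmetries. Our proofs do not use those results.

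\introheading{Why this result matters.}
Chung and Han \cite{CH} proved scattering for $0<\alpha<3$ when $E(u_0)<E(W)$
and $A(u_0)<A(W)$. Their hypotheses imply \eqref{crit}. Theorem~\ref{main}
removes the energy condition, and Corollary~\ref{cor} replaces both strict
inequalities by weak ones. For $\alpha=0$, the kinetic statement in
Theorem~\ref{main} is the three-dimensional case of the conjecture formulated by
Killip and Visan \cite{KV}. To our knowledge this case was open. We do not
address finite-time blow-up above the kinetic threshold, or other dimensions.

\introheading{The new estimates.}
The three-dimensional rigidity arguments of \cite{SZ,CH,ChW} need the stress
tensor of the solution to be positive at each time, either in every direction
or on every plane. The energy condition supplies this, but a kinetic bound does
not. For $\alpha=0$, plane positivity means $\|\nabla_{x_2,x_3}f\|_2^2>\frac23D(f)$
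in all orthonormal coordinates. It fails for multiples $f$ of
$W(\sqrt2x_1,x_2,x_3)$ as soon as $A(f)\ge\sqrt{8/9}\,G$. Condition \eqref{crit}
controls only the trace of the stress. Three estimates make the trace sufficient.

\introheading{1. Positivity after averaging in time.}
By momentum conservation, the time-integrated stress of a compact trajectory is
almost divergence free. In time $T$ the concentrated core sweeps out a set whose
planar projections have area $O(T)$. We show that such a set cannot carry an
averaged stress of rank two. A positive trace then forces long averages to be
positive semidefinite, up to a small error.

\introheading{2. A power gain at low frequencies.}
A virial estimate prevents the solution from occupying a ball of radius $R$
during more than a fraction $R^{-\epsilon}$ of a time interval of length $R^2$.
Inserted in the Duhamel formula, this improves the low-frequency bound of
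\cite{SZ,CH} by a power of the frequency.

\introheading{3. A strictly convex interaction weight.}
The power gain pays for a weight that grows like $|x|^{1+\gamma}$. Its Hessian
is comparable to a multiple of the identity, so it tolerates the error in the
first estimate.

\introheading{Related nonlinear Schr\"odinger methods.}
Kenig and Merle \cite{KM} introduced the compactness and rigidity scheme and
treated radial data. Nonradial data were treated by Killip and Visan \cite{KV}
in dimensions $d\ge5$ and by Dodson \cite{Dodson} for $d=4$. Su and Zhao
\cite{SZ} settled $d=3$ below the ground-state energy; see also \cite{CH2}. At
the energy $E(W)$, the radial theory is due to Duyckaerts and Merle \cite{DM}.
Its nonradial extension is in \cite{MMMZ} for $d=4$, and is due to Chen and Wang
\cite{ChW} for $d=3$. Thus Corollary~\ref{cor} is known when $\alpha=0$.

Our interaction estimate follows the frequency-localized method of
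\cite{CKSTT,SZ}. The implicit radius, the square produced by its motion, and the
use of future averages of the forcing are ideas of Su and Zhao. The bilinear
form of the kinetic term goes back to \cite{PV}. Lemma~\ref{planar} is a version
of Allard's constancy lemma \cite{Allard}. The link between the rank of a
divergence-free tensor and the dimension of its support comes from
\cite{DR,ADHR}.

\introheading{Hartree scattering and threshold dynamics.}
Li, Miao and Zhang \cite{LMZ} treated the nonradial problem with $p=2$ and
$d\ge5$. Li, Liu, Tang and Xu \cite{LLTX} classified radial threshold solutions
for general critical powers. From \cite{CH} we take the local theory and profile
decomposition for $\alpha>0$, the pressure identity, the Gaussian weights and
the selection of terminal times. We do not use the scattering theorems of
\cite{SZ,CH}.

\introheading{Conventions and organization.}
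We write $S(t)=e^{it\Delta}$, and $P_{\le N}$, $P_{>N}$, $P_N$ for smooth
Littlewood--Paley projections. The \emph{size} of a solution on $I$ is
$\sigma(I)=\int_I\int|u|^{10}$. Section~\ref{s2} reduces Theorem~\ref{main} to a
rigidity statement. Sections~\ref{s3}--\ref{s5} prove the three estimates, in the
order above, and Theorem~\ref{main}. Section~\ref{s6} treats the endpoint.

\section{Local theory and the critical trajectory}\label{s2}

This section collects the identities and the Cauchy theory that we need. It then
extracts a compact trajectory from a failure of Theorem~\ref{main}.

\subsection{The variational gap and the stress tensor}

Cauchy--Schwarz for the positive definite kernel $I_\alpha$, H\"older's
inequality and \eqref{sharp} give
\begin{equation}\label{gap}
 \int(I_\alpha*|f|^p)|f|^{p-2}|\phi|^2\le D(f)^{1-1/p}D(\phi)^{1/p}
 \le(D(f)/G)^{1-1/p}A(\phi).
\end{equation}
Taking $\phi=f$, we see that $D(f)\le b\le G$ implies
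\begin{equation}\label{gap2}
 D(f)\le(b/G)^{1-1/p}A(f),\qquad E(f)\ge\tfrac{p-1}{2p}A(f).
\end{equation}

For a function $v$ put $\rho=|v|^2$, $j=\im(\bar v\nabla v)$ and
$\mathsf T=\re(\nabla\bar v\otimes\nabla v)$. For a vector field $q$ put
\begin{gather*}
 \mathcal P_q(v)=\iint I_\alpha(x-y)\Big[\tfrac{2(p-2)}p\dv q(x)
 +\tfrac{2(3-\alpha)}pC_q(x,y)\Big]|v(x)|^p|v(y)|^p,\\
 C_q(x,y)=\frac{(q(x)-q(y))\cdot(x-y)}{|x-y|^2},\qquad
 \mathcal S_q(\Phi,v)=-2\re\int\Phi\,(2q\cdot\nabla\bar v+\bar v\dv q).
\end{gather*}
When $\alpha=0$, read $C_q=\frac13\dv q$. If $iv_t+\Delta v+\Phi=0$, then
\begin{equation}\label{virial}
 \partial_t\rho=-2\dv j-2\im(\Phi\bar v),\qquad
 \frac d{dt}\,2\!\int q\cdot j=4\int\nabla q:\mathsf T-\int\rho\,\Delta\dv q
 +\mathcal S_q(\Phi,v).
\end{equation}
Integration by parts and symmetrization give
$\mathcal S_q(F(v),v)=-\mathcal P_q(v)$. These identities are justified by
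mollification, as in \cite[Section~8]{CH}. We apply them to solutions when $q$
has compact support. When $q$ is only bounded, with bounded derivatives, we apply
them to $h=P_{>\nu}u\in C_tH^1$. With $l=u-h$, the source then satisfies
\begin{equation}\label{split}
 \mathcal S_q(P_{>\nu}F(u),h)=-\mathcal P_q(u)-\mathcal S_q(F(u),l)
 -\mathcal S_q(P_{\le\nu}F(u),h).
\end{equation}
The \emph{stress} of $v$ is the symmetric matrix $\Sigma(v)$ determined by
\[
 B:\Sigma(v)=\int B:\mathsf T-\tfrac14\mathcal P_{Bx}(v)
 \qquad\text{for all constant matrices }B.
\]
It is continuous on $\X$, invariant under $v\mapsto v_{r,x}$, and
$\tr\Sigma(v)=A(v)-D(v)$.

\subsection{Cauchy theory and profiles}

For $\alpha=0$ the next two statements are classical \cite{KM,Keraani,KVnotes}.
For $\alpha>0$ they come from \cite[Sections~3 and~4]{CH}.

\begin{proposition}[Local theory]\label{local}
Each datum in $\X$ generates a unique maximal solution $u\in C_t\X$ with
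$\nabla u\in L^{10}_tL^{30/13}_x\cap L^2_tL^6_x$ on compact time intervals. Its
energy is conserved. Small data give global solutions of small size. A solution
scatters forward if and only if it is bounded in $\X$ and has finite size on
$[t_0,T_+)$. If $v$ is bounded in $\X$ and has finite size on $I\ni t_0$, then
solutions with data tending to $v(t_0)$ eventually exist on $I$ and tend to $v$
in $L^\infty_t\X\cap L^{10}_{t,x}$.
\end{proposition}

\begin{proposition}[Nonlinear profiles]\label{profiles}
Let $u_n$ be solutions with $u_n(0)$ bounded in $\X$. Along a subsequence there
are maximal solutions $U_j$ and rescalings
$u_{j,n}(t)=U_j(s_{j,n}+t/r_{j,n}^2)_{r_{j,n},x_{j,n}}$ with the following
properties. Each sequence $s_{j,n}$ tends to a point in the lifespan of $U_j$, or
to $\pm\infty$, in which case $U_j$ scatters in that direction.
\begin{enumerate}
\item[(a)] For every $J$, the functionals $A$ and $D$ are asymptotically additive
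in $u_n(0)=\sum_{j<J}u_{j,n}(0)+R_n^J$. So all but finitely many $U_j$ are
small. We call the others large.
\item[(b)] Suppose that the large $u_{j,n}$ are uniformly bounded in
$L^\infty_t\X\cap L^{10}_{t,x}$ on intervals $I_n\ni0$. Then $u_n$ has bounded
size on $I_n$. After undoing the $j$th rescaling, $u_n$ tends to $U_j$ in
distributions on the interior of any limit of the rescaled intervals.
\end{enumerate}
\end{proposition}

The approximation behind (b) is stated in \cite[Theorem~4.9]{CH} for $I_n=\R$.
In its proof, the bounds for the approximate solution and its residual use only
that the large profiles are continuous paths with finite Strichartz norms. For
general $I_n$, continue these profiles by the free flow outside the relevant
interval and apply the stability theorem \cite[Theorem~3.9]{CH} on $I_n$. The
distributional convergence holds because the other profiles tend weakly to zero
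in the $j$th frame and the remainder is small in $L^{10}_{t,x}$.

\subsection{Almost periodic solutions}

A maximal solution is \emph{almost periodic} if $u(t)=(f_t)_{r(t),x(t)}$, where
the closure $\K$ of $\{f_t\}$ is a compact subset of $\X\setminus\{0\}$. Let
$L_b(E)$ be the supremum of $\sigma(I)$ over solutions with energy at most $E$
and with $D\le b$ on $I$.

\begin{lemma}[Compactness at the critical level]\label{PS}
Let $b\le G$ and $E_*>0$, and assume $L_b(E)<\infty$ for all $E<E_*$. Let $u_n$
satisfy $D\le b$ on $I_n\ni0$ and $\limsup E(u_n)\le E_*$. Suppose their sizes on
both sides of $0$ in $I_n$ tend to infinity. Then, after rescaling and
translating, a subsequence of $u_n(0)$ converges in $\X$. The limit generates an
almost periodic solution with energy $E_*$ and $D\le b$.
\end{lemma}
\begin{proof}
Apply Proposition~\ref{profiles}. By (a) and \eqref{gap2}, the profiles and
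remainders have asymptotically nonnegative energies, which control their
gradients. Suppose that $E'=\max_jE(U_j)<E_*$. Let $J_n$ be the largest
subinterval of $I_n$ of the form $[0,t_n]$ on which every large $u_{j,n}$ has
$D\le b+1$ and size at most $L_b(E')+1$. Part (b) applies on $J_n$. The set
$\{D\le b\}$ is closed and convex in $L^6$, so $D(U_j)\le b$ on the limit of the
rescaled intervals. Hence $U_j$ has size at most $L_b(E')$ there, and it
continues past any finite endpoint. Neither stopping condition is therefore
reached for large $n$. Thus $u_n$ has bounded size on the forward part of $I_n$,
a contradiction.

So one profile has energy $E_*$, the others vanish, and the remainder tends to
zero. If its times tended to $\pm\infty$, part (b) would bound the size on one
side. This proves convergence. By stability, the limit solution $v$ has $D\le b$
and infinite size in both directions. Applying what we have proved to
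$v(t_n+\cdot)$, for arbitrary $t_n$, shows that $v$ is almost periodic.
\end{proof}

We use the following properties of compact trajectories.

\begin{lemma}[Scale and center]\label{AP}
Let $u$ be almost periodic.
\begin{enumerate}
\item[(a)] It is global and has infinite size in both directions. Every $f\in\K$
generates an almost periodic solution with normalized orbit in $\K$.
\item[(b)] If $1\le\sigma(J)\le2n$ and $s,t\in J$, then $r(t)\sim_nr(s)$,
$|x(t)-x(s)|\lesssim_nr(s)$ and $|J|\sim_nr(s)^2$.
\item[(c)] $\sup_Ir^2/|I|\to0$ as $\sigma(I)\to\infty$.
\item[(d)] Some limit of rescalings of $u$, or of $\overline{u(-t)}$, has $r(t)\le1$
for $t\ge0$.
\item[(e)] $\|\nabla P_{\le\nu}u(t)\|_2+\|P_{\le\nu}F(u(t))\|_{6/5}
+\nu\|P_{>\nu}u(t)\|_2\to0$ as $\nu r(t)\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Global existence is \cite[Proposition~5.4]{CH}, whose local mass argument also
covers $\alpha=0$. The rest of (a), and (b), are the usual consequences of
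compactness and stability \cite[Section~5]{KVnotes}. If (c) fails, there are
$t_k\in I_k$ with $|I_k|\lesssim r(t_k)^2$ and $\sigma(I_k)\to\infty$. The
solutions rescaled at $t_k$ converge along a subsequence to a global solution, so
$\sigma(I_k)$ is bounded, a contradiction. For (d), take $\sigma(I_k)\to\infty$
and rescale at $t_k\in I_k$ with $r(t_k)\ge\frac12\sup_{I_k}r$. By (c), the
rescaled intervals exhaust a half-line. Finally, (e) holds for each fixed element
of $\K$, hence uniformly by compactness.
\end{proof}

The next three sections prove the following statement.

\begin{theorem}[Rigidity]\label{rigid}
There is no almost periodic solution such that $\sup_\K D<G$ and
$\int\im(\bar f\nabla f)=0$ for every $f\in\K\cap L^2$.
\end{theorem}

\section{Positivity of the time-averaged stress}\label{s3}

In this section $u$ is almost periodic and $\inf_\K\tr\Sigma>0$. Write
$\Sigma_I=|I|^{-1}\int_I\Sigma(u(t))\,dt$. We first prove a planar inequality,
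and then put momentum conservation in a form to which it applies.

\subsection{A planar constancy lemma}

\begin{lemma}[Stress on a set of small area]\label{planar}
Let $0\le\omega\in C_c^\infty(\R^2)$, and suppose that
\[
 \Big|\int\omega\dv V\Big|\le a_1\|\nabla V\|_\infty+a_0\|V\|_\infty
 \qquad\text{for all }V\in C_c^\infty(\R^2;\R^2).
\]
Then $\int\omega\lesssim a_1+a_0|\operatorname{supp}\omega|^{1/2}$.
\end{lemma}
\begin{proof}
By Hahn--Banach, $\nabla\omega=\dv M+m$ for measures with $\|M\|\lesssim a_1$ and
$\|m\|\lesssim a_0$. Put $L=2|\operatorname{supp}\omega|^{1/2}$. After
mollifying, $M$ and $m$ are smooth and $|\operatorname{supp}\omega|\le L^2/2$.
Let $\chi_L$ be the $L$-dilate of a smooth radial probability density that is
supported in $B_3$ and positive on $\overline{B_2}$. The Newtonian potential
$\Gamma$ of $\delta_0-\chi_L$ vanishes outside $B_{3L}$, and
\[
 \omega-\chi_L*\omega=\nabla^2\Gamma*M+\nabla\Gamma*m .
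\]
Convolution with $\nabla^2\Gamma$ is of weak type $(1,1)$ uniformly in $L$, and
$\|\nabla\Gamma\|_1\lesssim L$. Let $Q$ be a square of side $L$. On at least half
of $Q$ we have $\omega=0$. There the left side has modulus
$\gtrsim L^{-2}\int_Q\omega$, because $\omega\ge0$. The weak-type bound gives
$\int_Q\omega\lesssim\int_{7Q}(|M|+L|m|)$. Sum over a grid of squares.
\end{proof}

\subsection{Momentum conservation against Lipschitz fields}

The lemma allows only one derivative on the test field, whereas \eqref{virial}
contains three. A correction of the momentum removes the other two.

\begin{lemma}[An integrable stress]\label{measure}
Each $f\in\X$ has an associated matrix-valued measure $\mu_f$ with
$\mu_f(\R^3)=4\Sigma(f)$. It is covariant under translation and dilation, and it
is bounded and tight uniformly on compact sets of $f$. As $\sigma(I)\to\infty$,
\begin{equation}\label{divfree}
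 \Big|\int_I\int\nabla q:d\mu_{u(t)}\,dt\Big|
 \le o(1)\big(|I|\,\|\nabla q\|_\infty+|I|^{1/2}\|q\|_\infty\big),
\end{equation}
uniformly over smooth fields $q$ that are bounded with all their derivatives.
\end{lemma}
\begin{proof}
Let $\nu=|I|^{-1/2}$, $h=P_{>\nu}u$ and $\Phi=P_{>\nu}F(u)$, and let $\rho,j$ be
the densities of $h$. By Lemma~\ref{AP}(c), the quantities in Lemma~\ref{AP}(e)
are $o(1)$ on $I$. Put $h_s=e^{s\Delta}h$ and
$\Psi_s=e^{s\Delta}(\Delta h+\Phi)$. Since $\partial_th_s=i\Psi_s$,
\[
 \partial_t\im(\bar h_s\Delta h_s)=\partial_s\re(\bar h_s\Psi_s)
 -2\re(\Psi_s\Delta\bar h_s).
\]
Integration in $s$ gives $\Delta\rho=\varpi(h,\Phi)-2\partial_t\mathcal Z$, where
\[
 \mathcal Z=\int_0^\infty\im(\bar h_s\Delta h_s)\,ds,\qquad
 \varpi(h,\Phi)=2|\nabla h|^2-2\re(\bar h\Phi)
 -4\int_0^\infty\re(\Psi_s\Delta\bar h_s)\,ds.
\]
We have $\int_0^\infty\|e^{s\Delta}g\|_2^2\,ds=\frac12\|g\|_{\dot H^{-1}}^2$ and
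$L^{6/5}\subset\dot H^{-1}$. Hence $\varpi$ is a bounded quadratic map from
$\X\times L^{6/5}$ to $L^1$. The polarized identity gives $\int\varpi=0$. Also
$\|\mathcal Z\|_1\lesssim\nu^{-1}\|h\|_2=o(|I|)$ and $\|j\|_1=o(|I|^{1/2})$.

Define $\mu_f$ by
\[
 \int\nabla q:d\mu_f=4\int\nabla q:\mathsf T(f)-\int\varpi(f,F(f))\dv q
 -\mathcal P_q(f).
\]
Here $C_q(x,y)$ is written as the average of $\nabla q:n\otimes n$ over the
segment $[x,y]$ with direction $n$. All densities involved depend continuously on
$f$ in $L^1(\R^3)$ or $L^1(\R^6)$. This gives the stated properties of $\mu_f$.

Apply \eqref{virial} and \eqref{split} to $h$. By H\"older and Bernstein, the last
two terms in \eqref{split} are $o(1)(\|\nabla q\|_\infty+\nu\|q\|_\infty)$. Thus
\[
 \frac d{dt}\,2\!\int(q\cdot j-\mathcal Z\dv q)=\int\nabla q:d\mu_{u(t)}
 +o(1)(\|\nabla q\|_\infty+\nu\|q\|_\infty).
\]
Integrate over $I$.
\end{proof}

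\subsection{Exclusion of rank two}

An \emph{$n$-block} is a time interval with size in $[n,2n]$. Every compact
interval of size at least $n$ can be partitioned into $n$-blocks.

\begin{proposition}[Positivity of long averages]\label{psd}
For every $\eta>0$ there is $n$ such that $\Sigma_I\ge-\eta\,\Id$ whenever
$\sigma(I)\ge n$.
\end{proposition}
\begin{proof}
Let $\mathcal C$ be the compact set of limits of $\Sigma_{I_k}$ with
$\sigma(I_k)\to\infty$. Suppose that some element has $e\cdot\Sigma e<0$. For a
large constant $m$, a point $\Sigma_*\in\mathcal C$ farthest from
$B=m\,e\otimes e$ in the Euclidean norm also has $e\cdot\Sigma_*e<0$. Its trace is
positive, so it has two nonzero eigenvalues. Rotate so that the corresponding
eigenvectors span the plane of $x'=(x_1,x_2)$. The upper $2\times2$ block
$\Sigma_*'$ is then invertible.

\emph{Most blocks have the same average.}
Fix a small $\epsilon>0$. Take $I=I_k$ with $\Sigma_{I_k}\to\Sigma_*$, and
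partition it into $n$-blocks $J$. Then
\[
 \sum_J\frac{|J|}{|I|}|\Sigma_J-\Sigma_I|^2
 =\sum_J\frac{|J|}{|I|}|\Sigma_J-B|^2-|\Sigma_I-B|^2 .
\]
By the choice of $\Sigma_*$, we can fix $n$ so that for all large $k$
\begin{equation}\label{typical}
 \sum_J|J|\,|\Sigma_J-\Sigma_*|\le\epsilon|I|.
\end{equation}
Let $r_J,x_J$ be the scale and center at some time in $J$. By Lemmas~\ref{AP}(b)
and~\ref{measure}, there is $R=R(\epsilon,n)\ge1$ such that $\mu_{u(t)}$ has total
variation at most $\epsilon$ outside $B(x_J,Rr_J)$ for $t\in J$.

\emph{Smoothing at a variable scale.}
The scales $r_J$ may be very different, so we let the smoothing length depend on
position. Put
\[
 \ell_0(x')=\max_J\big(\epsilon^{-1}Rr_J-\epsilon|x'-x_J'|\big)_+ .
\]
Choose a smooth positive $\epsilon$-Lipschitz function $\ell$, constant near
infinity, with $\ell_0\le\ell\le\ell_0+\min_Jr_J$. Let $\ell_J=\ell(x_J')$, so that
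$Rr_J\le\epsilon\ell_J$. With a smooth even probability density $\chi$ on the unit
disk, and its dilates $\chi_\ell$, define
\[
 \omega=\sum_J|J|\,\chi_{\ell_J}(\cdot-x_J'),\qquad \int\omega=|I|.
\]
If $J'$ attains the maximum defining $\ell_0(x_J')$, then
$B(x_J',\ell_J)\subset B(x_{J'}',3\epsilon^{-2}Rr_{J'})$. Lemma~\ref{AP}(b)
therefore gives the area bound
\begin{equation}\label{area}
 |\operatorname{supp}\omega|\lesssim_{\epsilon,n}\sum_Jr_J^2\lesssim_n|I|.
\end{equation}

For $V\in C_c^\infty(\R^2;\R^2)$ put
$V_\ell(x')=\int V(x'+\ell(x')z)\chi(z)\,dz$. Then
$\|V_\ell\|_\infty\le\|V\|_\infty$ and
$\nabla V_\ell(x')=(\chi_{\ell(x')}*\nabla V)(x')+O(\epsilon\|\nabla V\|_\infty)$.
Consequently
\[
 \nabla V_\ell(x')=(\chi_{\ell_J}*\nabla V)(x_J')+O(\epsilon\|\nabla V\|_\infty)
 \qquad\text{for }|x'-x_J'|\le Rr_J .
\]
Use $q(x)=(V_\ell(x'),0)$ in \eqref{divfree}, and apply \eqref{typical}. For large
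$k$,
\[
 \Big|\int\omega\,\Sigma_*':\nabla V\Big|
 \le C\epsilon|I|\,\|\nabla V\|_\infty+o(1)|I|^{1/2}\|V\|_\infty,
\]
with $C$ independent of $\epsilon$ and $n$. Replacing $V$ by $(\Sigma_*')^{-1}V$
turns the left side into $|\int\omega\dv V|$. Lemma~\ref{planar} and \eqref{area}
now give
\[
 |I|\le C\epsilon|I|+C(\epsilon,n)\,o(1)|I|.
\]
This is false when $\epsilon$ is small and $k$ is large.
\end{proof}

\section{The no-waste formula and a power gain at low frequencies}\label{s4}

From now until the end of Section~\ref{s5}, $u$ satisfies the hypotheses of
Theorem~\ref{rigid}. By Lemma~\ref{AP}(d) we may assume $r(t)\le1$, and we work
on $t\ge0$. Approximating $\K$ by finitely many test functions and using
dispersion shows that $S(-T)u(T)\rightharpoonup0$ as $T\to\infty$. Hence, in
distributions,
\begin{equation}\label{nowaste}
 u(t)=-i\lim_{T\to\infty}\int_t^TS(t-s)F(u(s))\,ds .
\end{equation}
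The kernel $K_{N,s}$ of $S(s)P_N$ satisfies
\begin{equation}\label{kernel}
 \|K_{N,s}\|_{m'}\lesssim N^{3/m}(1+N^2|s|)^{3/2-3/m},\qquad1\le m\le2 .
\end{equation}
Put $Z(t)=\|u(t)\|_4^2$. HLS and H\"older give
\begin{equation}\label{L1}
 \int(I_\alpha*|v|^p)|v|^{p-1}\lesssim\|v\|_4^2\|v\|_6^{2p-3},
\end{equation}
so $\|F(u(t))\|_1\lesssim Z(t)$. We also use the refined Sobolev inequalities
\cite{GMO}
\begin{equation}\label{refined}
 \|v\|_4^2\lesssim\|\nabla v\|_2\sup_NN^{-1}\|P_Nv\|_\infty,\qquad
 \|v\|_6^2\lesssim\|\nabla v\|_2\sup_NN^{-1/2}\|P_Nv\|_\infty .
\end{equation}

\subsection{Spatial integrability}

The first lemma is proved for critical elements in \cite{SZ,CH}. We give a short
argument that covers all $\alpha$.

\begin{lemma}[A uniform $L^4$ bound]\label{L4}
$\sup_{t\ge0}Z(t)<\infty$.
\end{lemma}
\begin{proof}
Let $\beta_N=\sup_t\|P_Nu(t)\|_\infty$, so $\beta_N\lesssim N^{1/2}$. Fix $m<6$
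close to $6$ and put $1/\tilde m=1/m+2/3$, so that $1<\tilde m<6/5$. By HLS, a
Hartree product with one factor in $L^m$ and all other factors in $L^6$ belongs to
$L^{\tilde m}$. Write $l=P_{\le N}u$ and $h=u-l$. Then $|F(u)-F(l)|$ is bounded by
a multiple of $(I_\alpha*|h|^p)|h|^{p-1}$, plus products containing at least one
factor $|h|$ and two factors $|l|$. The first expression is $O(\|h\|_4^2)$ in
$L^1$. The others are
$O(\|l\|_6^2\|h\|_m)=O(N^{1/2-3/m}\|l\|_6^2)$ in $L^{\tilde m}$.

The same bound holds for $P_NF(l)$. Indeed, the kernel of $P_N$ has mean zero, and
\[
 \|F(l(\cdot-y))-F(l)\|_{\tilde m}\lesssim\|l\|_6^2\|l(\cdot-y)-l\|_m
 \lesssim|y|^{3/m-1/2}\|l\|_6^2 .
\]
The time integral of \eqref{kernel} is $O(N)$ at exponent $1$ and $O(N^{3/m})$ at
exponent $\tilde m$. So \eqref{nowaste} gives
\[
 \beta_N\lesssim N\sup_t\|P_{>N}u\|_4^2+N^{1/2}\sup_t\|P_{\le N}u\|_6^2 .
\]
Let $\eta=\sup_{N\le N_0}\sup_t\|\nabla P_{\le N}u\|_2$. Put
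$w_\varepsilon(N)=\max(N,\sqrt{\varepsilon N})$ and
$B_\varepsilon=\sup_N\beta_N/w_\varepsilon(N)$, which is finite. The function
$w_\varepsilon(N)/N$ is nonincreasing and $w_\varepsilon(N)/\sqrt N$ is
nondecreasing. For $N\le N_0$, apply \eqref{refined} to
$(P_{\le N_0}-P_{\le N})u$ and to $P_{\le N}u$. For $N>N_0$ use
$\beta_N\lesssim N^{1/2}$. We obtain
$B_\varepsilon\lesssim N_0^{-1/2}+\eta B_\varepsilon$. By Lemma~\ref{AP}(e), a
small $N_0$ lets us absorb the last term, uniformly in $\varepsilon$. Thus
$\beta_N\lesssim N$, and \eqref{refined} finishes the proof.
\end{proof}

\subsection{Occupation of balls and the power gain}

Only the trace of the stress enters the next estimate, because its weight is
nearly isotropic.

\begin{lemma}[Occupation bound]\label{occupation}
There is $\epsilon_1>0$ such that, for $R\ge1$, $y\in\R^3$ and $|I|=R^2$,
\[
 \int_I\|u(t)\|_{L^6(B(y,R))}^2\,dt\lesssim R^{2-\epsilon_1}.
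\]
\end{lemma}
\begin{proof}
Take $y=0$ and $L=R^{11/10}$. Let $\chi$ be a radial nonincreasing cutoff equal to
one on $B_1$. Put $w=(1+|x|^2/R^2)^{-\epsilon/2}\chi(x/L)^2$, $q=xw$,
$\phi=\sqrt w\,u$ and $\zeta=(R/L)^\epsilon$. Then
\[
 |x||\nabla w|+|x|^2|\Delta\dv q|\lesssim\epsilon w+\zeta,\qquad
 |x||\nabla\sqrt w|\lesssim\epsilon\sqrt w+\sqrt\zeta .
\]
By Hardy's inequality for $\phi$ and $u$, the two linear terms in \eqref{virial}
sum to at least $(4-C\epsilon)A(\phi)-C_\epsilon\zeta$. Since $w$ is radial and
nonincreasing, $\dv q\le3w$ and
\[
 2C_q(x,y)-w(x)-w(y)=\frac{(w(x)-w(y))(|x|^2-|y|^2)}{|x-y|^2}\le0 .
\]
Therefore $\mathcal P_q(u)\le4\int w(I_\alpha*|u|^p)|u|^p\le4(1-c)A(\phi)$, by
\eqref{gap}. For small $\epsilon$ we get
$\frac d{dt}2\int q\cdot j\ge cA(\phi)-C\zeta$. By Lemma~\ref{L4},
$|\int q\cdot j|\lesssim L\|u\|_{L^2(B_{CL})}\lesssim L^{7/4}=R^{77/40}$.
Integrate in time and use Sobolev's inequality for $\phi$.
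\end{proof}

Define the bounded function
\[
 Y(t)=\sup_{\tau>0}\Big(\frac1\tau\int_t^{t+\tau}Z^{3/2}\Big)^{2/3}.
\]

\begin{proposition}[Power gain]\label{gain}
There is $\epsilon_0\in(0,1)$ such that
$\|P_Nu(t)\|_\infty\lesssim N^{1+\epsilon_0}Y(t)$ for all $N>0$ and $t\ge0$.
\end{proposition}
\begin{proof}
Equations \eqref{nowaste} and \eqref{kernel} give the bound $NY(t)$, so we may take
$N$ small. Let $R=N^{-1-\beta}$ and $\tau=N^{-2-\beta/2}$, with $\beta>0$ small.
We estimate $P_Nu(t,y)$. In \eqref{nowaste}, times $s\ge t+\tau$ contribute
$O(\tau^{-1/2}Y)=O(N^{1+\beta/4}Y)$.

For the earlier times, consider first $|x-y|\ge R\gg N\tau$. Nonstationary phase
bounds the kernel there by $N^3(NR)^{-10}$, so this region contributes
$O(N^{1+\beta}Y)$. On $B=B(y,R)$, the proof of \eqref{L1} gives
$\|F(u)\|_{L^1(B)}\lesssim Z\|u\|_{L^6(B)}^a$, with $a=\alpha$ if $\alpha>0$ and
$a=3$ if $\alpha=0$. By H\"older's inequality and Lemma~\ref{occupation}, the
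contribution of $B$ is at most a constant times
\[
 N^3\int_t^{t+R^2}Z\,\|u\|_{L^6(B)}^a\,ds\lesssim N^3R^{2-\epsilon_2}Y(t),
\]
where $\epsilon_2>0$ does not depend on $\beta$. Take $\beta=\epsilon_2/4$.
\end{proof}

\subsection{Selection of terminal times}

To use a power gain, we must know that $K(T)=\int_0^TZ^2$ grows like a power of $T$.

\begin{lemma}[Terminal times]\label{terminal}
There are arbitrarily large $T$ with $K(T)\ge\frac12T^{1/4}$ and
$\int_0^TY^2\lesssim K(T)$.
\end{lemma}
\begin{proof}
Suppose that $K(T)\le T^{1/4}$ for all large $T$. For $0\le t\le T$ write
$u=v+b$, where $b(t)=S(t-T)u(T)$. Then $v(T)=0$, and $v\in C_tL^2$ by the endpoint
Strichartz estimate. Since $F(u)\bar u$ is real,
$\frac d{dt}\|v\|_2^2=2\im\int F(u)\bar b$. By \eqref{nowaste},
$\|b(t)\|_\infty\lesssim\int_T^\infty(s-t)^{-3/2}Z(s)\,ds$. Hence
\[
 \|u(0)-S(-T)u(T)\|_2^2\lesssim\iint_{0<t<T<s}(s-t)^{-3/2}Z(t)Z(s)\,ds\,dt .
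\]
Average over $T\in[T_1,2T_1]$. The part $s\le4T_1$ is at most
\[
 T_1^{-1}\iint_{0<t<s<4T_1}(s-t)^{-1/2}Z(t)Z(s)\lesssim T_1^{-1/2}K(4T_1)
 \lesssim T_1^{-1/4}.
\]
The part $s>4T_1$ is
$O(\int_0^{2T_1}Z\cdot\int_{4T_1}^\infty s^{-3/2}Z)=O(T_1^{-1/4})$, by
Cauchy--Schwarz on dyadic intervals. As $S(-T)u(T)\rightharpoonup0$, this forces
$u(0)=0$, which is false.

So $K(T_0)\ge T_0^{1/4}$ for arbitrarily large $T_0$. Choose $T\ge T_0$ with
$K(T)/T\ge\frac12\sup_{T'\ge T_0}K(T')/T'$. Then $K(T)\ge\frac12T^{1/4}$. For
$t\le T$, averages of length $\tau\ge T$ contribute at most $4K(T)/T$ to $Y(t)^2$.
Shorter averages are controlled by the maximal inequality in $L^{4/3}(0,2T)$,
together with $K(2T)\le4K(T)$.
\end{proof}

\section{Strictly convex interaction weights and rigidity}\label{s5}

Fix $\gamma=\epsilon_0/100$. Constants may depend on $\gamma$ and $u$. We build a
weight with growth $|x|^{1+\gamma}$, bound its interaction form below in terms of
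$\Sigma$, and then average in time.

\subsection{The weight and the principal form}

Let $\psi_s(x)=e^{-|x|^2/(2s^2)}$. As in \cite{CH}, let $k_s$ be the radial function
with $k_s''=s^{-1}\psi_s$ and $k_s(0)=k_s'(0)=0$. Direct computation gives
\begin{gather*}
 |\nabla k_s|\lesssim1,\qquad
 s^{-1}\psi_s\,\Id\le\nabla^2k_s\lesssim(s+|x|)^{-1}\Id,\qquad
 |\nabla^3k_s|\lesssim(s+|x|)^{-2},\\
 \partial_s\nabla k_s=\nabla\psi_s,\qquad
 -\Delta^2k_s=2s^{-3}\psi_s-s^{-1}\Delta\psi_s .
\end{gather*}
Both terms in the last expression have nonnegative Fourier transforms. For
$0<\lambda\le\Lambda$ put
\[
 k=\int_0^\Lambda k_{\max(s,\lambda)}\,d(s^\gamma),\qquad H=\nabla^2k,\qquad
 w(x)=(\lambda+|x|)^{\gamma-1}.
\]
Integrating the bounds above, we find that $H\ge0$ and
\begin{equation}\label{weight}
 \begin{gathered}
 \|\nabla k\|_\infty+\||x|H\|_\infty+\|\Delta^2k\|_1\lesssim\Lambda^\gamma,\qquad
 \partial_\lambda\nabla k=\lambda^\gamma\nabla\psi_\lambda,\\
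 |H|+\lambda|\nabla H|+\lambda|\partial_\lambda H|\lesssim w,\qquad
 H\ge(cw-C\Lambda^{\gamma-1})\Id .
 \end{gathered}
\end{equation}
For the lower bound, keep only $s\in[\lambda+|x|,2(\lambda+|x|)]$. If this range
is not contained in $[0,\Lambda]$, then $w\lesssim\Lambda^{\gamma-1}$.

For $h\in H^1$, with densities $\rho,j,\mathsf T$, put $q=\nabla k*\rho$ and
\[
 \mathcal B(h)=4\iint H(x-y):\big[\mathsf T(x)\rho(y)-j(x)\otimes j(y)\big]
 -\mathcal P_q(h).
\]

\begin{lemma}[Reduction to the stress]\label{static}
For each $\eta>0$ there are $R$ and a neighborhood of $\K$ in $\X$ with the
following property. If $h\in H^1$ lies in this neighborhood and
$R\le\lambda\le\Lambda$, then
\[
 \mathcal B(h)\ge4\mathcal A:\Sigma(h)-\eta U-C\Lambda^{\gamma-1}\|h\|_2^2,
 \qquad\mathcal A=(H*\rho)(0),\quad U=(w*\rho)(0).
\]
\end{lemma}
\begin{proof}
Let $\vartheta$ be the $L$-dilate of a smooth function with values in $[0,\pi/2]$,
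equal to $0$ on $B_{1/2}$ and to $\pi/2$ outside $B_1$. Put $v=h\cos\vartheta$ and
$g=h\sin\vartheta$. Then
\[
 \rho=\rho_v+\rho_g,\qquad j=j_v+j_g,\qquad
 \mathsf T=\mathsf T_v+\mathsf T_g-\rho\,\nabla\vartheta\otimes\nabla\vartheta .
\]
We write $o(1)$ for a quantity that is made small by taking first $L$ large, then
the neighborhood small, then $R$ large. By compactness, $\|\nabla g\|_2$,
$\|h\nabla\vartheta\|_2$ and $\|h\|_{L^6(|x|>L/2)}$ are $o(1)$.

\emph{The core.}
For $|x|\le L$ we have $|H(x-y)-H(y)|\lesssim(L/\lambda)w(y)$. Hence the terms with
$\mathsf T_v$ and $\nabla\vartheta$, together with $-\mathcal P_q(v)$, sum to
$4\mathcal A:\Sigma(h)+o(1)U$.

\emph{The current.}
Put $M=\int_{B_\lambda}\rho$, so that $\lambda^{\gamma-1}M\lesssim U$. We claim
that $|\int j_v|=o(1)M^{1/2}$. Given $\epsilon>0$ and $f\in\K$, choose $L_f$ and
then $R_f$ so that
\[
 \int_{|x|>L_f/2}|\nabla f|^2<\epsilon^2,\qquad
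 \Big|\int\cos^2\vartheta_{L_f}\,j(f)\Big|<\epsilon\|f\|_{L^2(B_{R_f})}.
\]
This is possible because $f$ has either infinite mass or zero momentum. Both
conditions are open, so finitely many choices cover a neighborhood of $\K$. For
$\lambda\ge L$, with $L$ larger than all these $L_f$ and $R_f$, Cauchy--Schwarz on
$L_f/2<|x|<L$ gives $|\int j_v|\le2\epsilon M^{1/2}$. This proves the claim.

We also have $\|j_v\|_1\lesssim M^{1/2}$ and
$\int w|j|\lesssim(\lambda^{\gamma-1}U)^{1/2}$. So the terms of
$\iint H:j\otimes j$ that contain $j_v$ are $o(1)U$. Next write $j_g=|g|a$, so that
$\mathsf T_g=\nabla|g|\otimes\nabla|g|+a\otimes a$. Since $H$ is even and
nonnegative,
\[
 \iint H:j_g(x)\otimes j_g(y)\le\iint H:(a\otimes a)(x)\,\rho(y).
\]
By \eqref{weight}, the terms with $\mathsf T_g$ and $j_g\otimes j_g$ therefore sum
to at least
\[
 c\,\mathcal H-C\Lambda^{\gamma-1}\|h\|_2^2,\qquad
 \mathcal H=\iint w(x-y)\big|\nabla|g|(x)\big|^2\rho(y).
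\]

\emph{The pressure of the tail.}
Fix $y$, and let $q_y=\nabla k(\cdot-y)$ and $w_y=w(\cdot-y)$. The average of $w_y$
over a segment is at most a constant times its value at either endpoint, because
$\gamma>0$. Put
$e=|h|^p-|v|^p$, so $0\le e\lesssim|g|^2|h|^{p-2}1_{|x|>L/2}$. By HLS,
\begin{align*}
 |\mathcal P_{q_y}(h)-\mathcal P_{q_y}(v)|
 &\lesssim\int w_y\,e\,(I_\alpha*|h|^p)+\int w_y|v|^p(I_\alpha*e)\\
 &\le o(1)\big(\|w_y^{1/2}g\|_6^2+w(y)\big).
\end{align*}
The inequality $\dv(x(\lambda+|x|)^{\gamma-3})\ge\gamma(\lambda+|x|)^{\gamma-3}$
gives the Hardy estimate
\[
 \int(\lambda+|x-y|)^{\gamma-3}|g|^2\le4\gamma^{-2}\int w_y|\nabla|g||^2 .
\]
With Sobolev's inequality, this yields
$\|w_y^{1/2}g\|_6^2\lesssim\int w_y|\nabla|g||^2$. Integrating against $\rho(y)$, we
get $|\mathcal P_q(h)-\mathcal P_q(v)|\le o(1)(\mathcal H+U)$. The term
$c\,\mathcal H$ absorbs the first part.
\end{proof}

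All terms in the lemma have the same homogeneity. So it applies to
$h=P_{>\nu}u(t)$ when $\nu$ is small and $\lambda\ge Rr(t)$, with $\mathcal A$ and $U$
evaluated at $x(t)$.

\subsection{The selected radius}

From here on $h=P_{>\nu}u$, $l=u-h$, and
\[
 a=\|h\|_4^4,\qquad\mathcal R=-2\im(\bar hP_{>\nu}F(u)),\qquad
 \mathcal G(t,\lambda)=\iint\psi_\lambda(x-y)\rho(x)\rho(y).
\]
Since $F(u)\bar u$ is real, Lemma~\ref{AP}(e) gives
$\kappa_\nu:=\sup_t\|\mathcal R\|_1\to0$ as $\nu\to0$. By Plancherel,
$\lambda^{-3}\mathcal G$ is nonincreasing in $\lambda$ and tends to a constant
multiple of $a$ as $\lambda\to0$. Following \cite{SZ,CH}, define $\lambda(t)$ as
the unique root of $\mathcal G(t,\lambda)=\theta\lambda^4$.

\begin{lemma}[Evolution of the radius]\label{radius}
Given a large $R$, there is $\theta>0$ such that for all small $\nu$ the root is
$C^1$ and satisfies $Rr(t)\le\lambda(t)\lesssim_\theta1$ and $a\lesssim\lambda$. With
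$\mathcal N=2\iint\nabla\psi_\lambda(x-y)\cdot j(x)\rho(y)$,
\begin{equation}\label{motion}
 \lambda'\mathcal N\ge-C\kappa_\nu^2\lambda,\qquad
 \frac{|\lambda'|}\lambda\le C\Big(\frac1{\lambda r}+\frac{\kappa_\nu}{r^2}\Big),
\end{equation}
where $C$ is independent of $R$, $\theta$ and $\nu$.
\end{lemma}
\begin{proof}
By compactness there is $R_0$ such that $h$ has mass $\gtrsim r^2$ in
$B(x(t),R_0r)$ for small $\nu$. So $\mathcal G\ge cr^4$ for $\lambda\ge R_0r$, and
$\theta=\min(c,1)R^{-4}$ gives $\lambda(t)\ge Rr$. Lemma~\ref{L4} gives
$\theta\lambda\lesssim a\lesssim1$. Splitting $\widehat\rho$ at frequency
$1/\lambda$,
\[
 a\lesssim\lambda^{-3}\mathcal G+\lambda\|\rho\|_{\dot H^{1/2}}^2\lesssim\lambda,
\]
because $\|\rho\|_{\dot H^{1/2}}\lesssim\|\nabla\rho\|_{3/2}\lesssim1$.

By \eqref{virial}, $\partial_t\mathcal G=2(\mathcal N+\mathcal N_1)$, where
$\mathcal N_1=\int\mathcal R\,(\psi_\lambda*\rho)$. The implicit function theorem
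gives
\[
 \lambda'\mathcal D=2(\mathcal N+\mathcal N_1),\qquad
 \mathcal D=4\theta\lambda^3-\partial_\lambda\mathcal G\ge\mathcal G/\lambda .
\]
Let $M_Q$ be the masses of $h$ in a grid of cubes of side $\lambda$. Then
$\mathcal G\sim\sum M_Q^2$, so
\[
 |\mathcal N_1|\lesssim\kappa_\nu\mathcal G^{1/2},\qquad
 |\mathcal N|\lesssim\lambda^{-1}\Big(\sum M_Q^3\Big)^{1/2}
 \lesssim\lambda^{-1}\mathcal G^{3/4}.
\]
With $\mathcal G\gtrsim r^4$, this proves the second inequality in \eqref{motion}.
The first follows from
$\lambda'\mathcal N=2\mathcal N(\mathcal N+\mathcal N_1)/\mathcal D
\ge-\mathcal N_1^2/(2\mathcal D)$.
\end{proof}

With this radius, the weight seen by the core changes little during one block.
This is what allows Proposition~\ref{psd} to be used.

\begin{proposition}[Coercivity on average]\label{average}
There is $\theta>0$ such that, for $\nu$ small and $T,\Lambda$ large,
\[
 \int_0^T\mathcal B(h(t))\,dt\ge-C\Lambda^{\gamma-1}\nu^{-2}T .
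\]
\end{proposition}
\begin{proof}
We choose in turn a small $\eta$, the integer $n$ of Proposition~\ref{psd}, a large
$R$, the level $\theta$ of Lemma~\ref{radius}, and a small $\nu$.
Proposition~\ref{psd} applies because $\tr\Sigma\ge c_0>0$ on $\K$, by
\eqref{gap2}.

Regard $\mathcal A=H*\rho$ and $U=w*\rho$ as functions of $(t,x,\lambda)$. For
$|x-x(t)|\le\lambda$ and $\lambda\ge R_0r$ we have $U\gtrsim\lambda^{\gamma-1}r^2$.
By \eqref{weight} and \eqref{virial}, the $x$ and $\lambda$ derivatives of
$\mathcal A$ and $U$ are $O(U/\lambda)$. Their time derivatives are bounded by a
multiple of
\[
 \lambda^{-1}(w*|j|)+\lambda^{\gamma-1}\kappa_\nu
 \lesssim\Big(\frac1{\lambda r}+\frac{\kappa_\nu}{r^2}\Big)U .
\]
Now evaluate at $(t,x(t),\lambda(t))$ for $t$ in an $n$-block $J$, and let
$\mathcal A_J,U_J$ be the values at one time in $J$. By Lemma~\ref{AP}(b) and
\eqref{motion},
\[
 |\mathcal A-\mathcal A_J|+|U-U_J|\le C_n(R^{-1}+\kappa_\nu)U_J\le\eta U_J .
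\]
Also $|\Sigma(h)-\Sigma(u)|\le\eta$ and $\|h\|_2\lesssim\nu^{-1}$. So
Lemma~\ref{static} gives
\[
 |J|^{-1}\int_J\mathcal B\,dt\ge4\mathcal A_J:\Sigma_J-C\eta U_J
 -C\Lambda^{\gamma-1}\nu^{-2}.
\]
The matrix $\Sigma_J+\eta\Id$ is nonnegative and has trace at least $c_0$. By
\eqref{weight}, $\mathcal A_J\ge(cU_J-C\Lambda^{\gamma-1}\nu^{-2})\Id$ and
$|\mathcal A_J|\lesssim U_J$. Therefore
\[
 \mathcal A_J:\Sigma_J\ge(cc_0-C\eta)U_J-C\Lambda^{\gamma-1}\nu^{-2}.
\]
The constants are independent of $\eta$. Take $\eta$ small and sum over a partition
of $[0,T]$ into $n$-blocks.
\end{proof}

\subsection{The projected source and rigidity}

Let $\mathcal M(t)=2\iint\nabla k(x-y)\cdot j(x)\rho(y)$, with $\lambda=\lambda(t)$.
Put $\tilde q(y)=\int\nabla k(x-y)\cdot j(x)\,dx$. By \eqref{virial},
\begin{equation}\label{balance}
 \mathcal M'=Q+\mathcal B+\lambda^\gamma\lambda'\mathcal N+\mathcal E,
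\end{equation}
where
\[
 Q=-\iint\Delta^2k(x-y)\rho(x)\rho(y),\qquad
 \mathcal E=\mathcal S_q(P_{>\nu}F(u),h)+\mathcal P_q(h)+2\int\tilde q\,\mathcal R .
\]
The formula for $\Delta^2k_s$ gives
$Q\ge2\lambda^{\gamma-3}\mathcal G=2\theta\lambda^{1+\gamma}$.

\begin{lemma}[The source]\label{source}
$|\mathcal E|\lesssim\Lambda^\gamma\nu^{\epsilon_0}YZ$.
\end{lemma}
\begin{proof}
Divide $k$ by $\Lambda^\gamma$. By \eqref{weight} and Hardy's inequality,
$\|q\|_\infty\lesssim\nu^{-2}$ and
$\|\nabla q\|_\infty+\|\tilde q\|_\infty\lesssim\nu^{-1}$. Proposition~\ref{gain}
gives $\nu^{-1}\|l\|_\infty+\nu^{-2}\|\nabla l\|_\infty\lesssim\nu^{\epsilon_0}Y$.
Use \eqref{split} and
$\mathcal R=2\im(F(u)\bar l)+2\im(\bar hP_{\le\nu}F(u))$. By \eqref{L1},
\[
 |\mathcal P_q(u)-\mathcal P_q(h)|\lesssim\|\nabla q\|_\infty\|l\|_\infty Z
 \lesssim\nu^{\epsilon_0}YZ .
\]
The terms that pair $F(u)$ with $l$ obey the same bound, since
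$\|F(u)\|_1\lesssim Z$.

In the remaining terms, move $P_{\le\nu}$ off $F(u)$. It suffices to bound the
$L^\infty$ norms of $P_{\le\nu}(q\cdot\nabla h)$, $P_{\le\nu}(h\dv q)$ and
$P_{\le\nu}(\tilde qh)$ by $C\nu^{\epsilon_0}Y$. For the frequencies $N\lesssim\nu$
of $h$, this follows as for $l$. For $N\gg\nu$, only the part $\widetilde P_N$ of
each weight at frequency comparable to $N$ contributes. Since
$\|\Delta^2k\|_1\lesssim1$, we have $\|\widetilde P_N\nabla k\|_1\lesssim N^{-3}$.
Hence
\[
 \|\widetilde P_Nq\|_1\lesssim N^{-3}\nu^{-2},\qquad
 \|\widetilde P_N\tilde q\|_1\lesssim N^{-3}\nu^{-1}.
\]
As $\|P_{\le\nu}\|_{L^1\to L^\infty}\lesssim\nu^3$, the total is at most a constant
times $\sum_{N\gg\nu}\nu N^{-2}\|P_Nu\|_\infty\lesssim\nu^{\epsilon_0}Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigid}]
Take a large $T$ from Lemma~\ref{terminal}. Put $K=K(T)$, $\nu=T^{-1/20}$ and
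$\Lambda=T^2$. By \eqref{refined} and Proposition~\ref{gain},
$Z^2\lesssim a+\nu^{2\epsilon_0}Y^2$. So $\int_0^Ta\gtrsim K\gtrsim1$, and
H\"older's inequality gives $\int_0^Ta^{1+\gamma}\gtrsim T^{-\gamma}K$. By
Lemma~\ref{radius},
\[
 Q+\lambda^\gamma\lambda'\mathcal N\ge\theta\lambda^{1+\gamma}\gtrsim a^{1+\gamma}.
\]
Integrate \eqref{balance}, using $|\mathcal M|\lesssim\Lambda^\gamma\nu^{-3}$,
Proposition~\ref{average} and Lemma~\ref{source}. We obtain
\[
 T^{-\gamma}K\lesssim\Lambda^\gamma\big(\nu^{-3}+\Lambda^{-1}\nu^{-2}T
 +\nu^{\epsilon_0}K\big)
 \lesssim T^{2\gamma}\big(T^{3/20}+T^{-5\gamma}K\big)\lesssim T^{-3\gamma}K .
\]
The last step uses $K\ge\frac12T^{1/4}$ and $5\gamma<1/10$. The constants do not
depend on $T$, so this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $b<G$ and suppose that $L_b(E)=\infty$ for some $E$. By \eqref{gap2} and the
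small-data theory, $E_*=\sup\{E:L_b(E)<\infty\}$ is positive and finite. Take
solutions with $D\le b$, energies at most $E_*+1/n$ and diverging sizes. Translate
time so that $0$ bisects each size. Lemma~\ref{PS} produces an almost periodic
solution with $E=E_*$ and $D\le b$ on $\K$.

Let $f\in\K\cap L^2$. By Lemma~\ref{AP}(a), its solution $v$ has infinite size and
$D\le b$. It stays in $H^1$, by the endpoint Strichartz estimate. The Galilean
transform $e^{i\xi\cdot x-it|\xi|^2}v(t,x-2\xi t)$ has the same size and the same
values of $D$. If $f$ had nonzero momentum, a suitable $\xi$ would lower the energy
below $E_*$, which is impossible. The hypotheses of Theorem~\ref{rigid} thus hold,
a contradiction. Hence $L_b(E)<\infty$ for every $E$.

Under \eqref{crit}, $u$ is therefore bounded in $\X$ and has finite size near
$T_+$, so it scatters. The kinetic criterion follows from \eqref{sharp}.
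\end{proof}

\section{Dynamics at the kinetic endpoint}\label{s6}

Theorem~\ref{main} makes a nonscattering solution approach the ground states along
a sequence of times. We upgrade this to convergence by the virial method of
\cite{DM}; see \cite{MMMZ,ChW} for other nonradial versions. Let $\mathcal O$ be the
set of ground states. In this section $\|f\|=\|\nabla f\|_2$,
$d(f)=\operatorname{dist}(f,\mathcal O)$ and $\delta(f)=G-A(f)$. When $E(f)=E(W)$,
\[
 D(f)=G-p\,\delta(f),\qquad A(f)-D(f)=(p-1)\delta(f).
\]
In that case $\delta(f)=0$ only if $f\in\mathcal O$. So $\delta$ has constant sign
along any solution of energy $E(W)$.

\subsection{Solutions trapped near the ground states}

By sharp HLS and the Bianchi--Egnell inequality \cite{BE},
\begin{equation}\label{BE}
 A(f)-G^{1-1/p}D(f)^{1/p}\ge A(f)-G\|f\|_6^2/\|W\|_6^2
 \gtrsim\operatorname{dist}(f,\R_+\mathcal O)^2 .
\end{equation}
The proof in \cite{BE} applies to complex $f$. The imaginary part contributes the
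form $\int(|\nabla v|^2+W^{-1}\Delta W\,v^2)$, which is coercive modulo $W$. At energy
$E(W)$ the left side of \eqref{BE} is $O(\delta^2)$. Hence $d(f)\sim|\delta(f)|$ when
$E(f)=E(W)$ and $|\delta(f)|$ is small.

Let $q=x\chi(x/R)$, where the smooth cutoff $\chi$ equals one on $B_1$. Put
$\mathcal V_R=2\int q\cdot j$, and let $\mathcal B_R$ be its derivative along the
flow, given by \eqref{virial}. For $W'=e^{i\theta}W_{r,x}$ and $\|f-W'\|\le1$,
\begin{equation}\label{localvirial}
 |\mathcal V_R(f)|\lesssim R^2\|f-W'\|,\qquad
 |\mathcal B_R(f)-4(A-D)(f)|\le\big(o(1)+C\|f-W'\|\big)\|f-W'\|,
\end{equation}
where $o(1)\to0$ as $R/(r+|x|)\to\infty$. Indeed, $\mathcal V_R$ and
$\mathcal B_R-4(A-D)$ vanish at $W'$. The second functional has uniformly bounded
second derivative, and its first derivative at $W'$ is controlled by the tail of
$W'$ in $|y|>R$.

\begin{lemma}[Convergence and symmetry]\label{trapped}
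There is $\delta_0>0$ with the following property. If $E(u)=E(W)$ and
$|\delta(u(t))|\le\delta_0$ on $[t_0,T_+)$, then $T_+=\infty$ and $u$ converges
exponentially to a ground state. It is radial about the center of that ground state.
\end{lemma}
\begin{proof}
\emph{The time-one map.}
By HLS, $F:L^6\to L^{6/5}$ is $C^2$, and $F''$ is locally H\"older continuous of some
order $\beta>0$. We have $\nabla F(v)=F'(v)\nabla v$, and $F'(W)$ maps $L^2$ to
$L^{6/5}$. On $[0,1]$ put $\|g\|_X=\|\nabla g\|_{L^\infty L^2\cap L^2L^6}$. For
$N(g)=F(W+g)-F(W)-F'(W)g$ and small $g,\tilde g$, these facts give
\[
 \|\nabla(F'(W)g)\|_{6/5}\lesssim\|g\|,\qquad
 \|\nabla(N(g)-N(\tilde g))\|_{L^2L^{6/5}}
 \lesssim(\|g\|_X+\|\tilde g\|_X)^\beta\|g-\tilde g\|_X .
\]
By Strichartz estimates, the flow near $W$ is bi-Lipschitz for times in $[0,1]$. Its
time-one map $\Psi$ satisfies
\begin{equation}\label{C1}
 \|\Psi f-\Psi\tilde f-\mathcal L(f-\tilde f)\|
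 \lesssim(\|f-W\|+\|\tilde f-W\|)^\beta\|f-\tilde f\|,
\end{equation}
where the invertible real-linear map $\mathcal L$ is the linearized flow at time one.

\emph{Convergence.}
Let $f_0$ be the image of $u(t_0)$ under a phase rotation, translation and dilation
for which $\|f_0-W\|=d(f_0)$. Obtain $f_{n+1}$ from $\Psi f_n$ in the same way, and put
$d_n=d(f_n)$. Each $f_n$ is a symmetry image of $u$ at a later time, so
$d_n\lesssim\delta_0$. The symmetry applied to $\Psi f_n$ is within $O(d_n)$ of the
identity. It changes $\mathcal V_R$ by $O_R(d_n^2)$, since it replaces $q$ by a nearby
field and $W$ is real. Along the solution from $f_n$ we have $|\delta|\sim d_n$ for
$0\le t\le1$. For $R$ large and $\delta_0$ small, \eqref{localvirial} gives
\[
 \pm\big(\mathcal V_R(f_{n+1})-\mathcal V_R(f_n)\big)\ge cd_n,\qquad
 |\mathcal V_R(f_n)|\le Cd_n,
\]
with the sign of $\delta$. So $\sum d_n<\infty$ and $\sum_{k\ge n}d_k\le Cd_n$, and
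$d_n$ decays exponentially. The products of the symmetries then converge
exponentially. Thus $T_+=\infty$ and, after one fixed symmetry,
$\|u(t)-W\|\lesssim e^{-ct}$.

\emph{Symmetry.}
Consider functions odd in $x_1$. The map $\mathcal L$ preserves this subspace and fixes
$\partial_1W$. It also preserves the Hessian $E''(W)$, by conservation of energy.
Expanding \eqref{BE} at $W$ in an odd direction $v$ gives
$E''(W)[v,v]\sim\operatorname{dist}(v,\R\partial_1W)^2$. So the component of
$\mathcal L^{-k}v$ orthogonal to $\partial_1W$ stays bounded, and
$\|\mathcal L^{-k}v\|\lesssim(1+k)\|v\|$.

Let $v_n$ be $u(n)$ minus its reflection in $x_1$. By \eqref{C1},
$v_{n+1}=\mathcal Lv_n+e_n$, with $e_n$ odd and $\|e_n\|\lesssim e^{-c\beta n}\|v_n\|$.
As $v_n$ decays exponentially, $v_n=-\sum_{k\ge n}\mathcal L^{n-k-1}e_k$. Hence
\[
 \sup_{k\ge n}\|v_k\|\lesssim e^{-c\beta n}\sup_{k\ge n}\|v_k\|,
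\]
and $v_n=0$ for large $n$. The same argument applies to every plane through the
origin. By uniqueness, $u$ is radial.
\end{proof}

\subsection{Exclusion of returns}

\begin{lemma}[No radial compact trajectory]\label{noreturn}
No radial almost periodic solution has $E=E(W)$ and $A<G$.
\end{lemma}
\begin{proof}
Let $v$ be such a solution and write $\delta(t)=\delta(v(t))>0$. By
Theorem~\ref{main}, $\liminf\delta(t)=0$ as $t\to\pm\infty$. For small $\epsilon$, let
$I$ be the maximal interval containing $0$ on which $\delta\ge\epsilon$. It is compact,
and it exhausts $\R$ as $\epsilon\to0$.

Radial symmetry and compactness give $|x(t)|\lesssim r(t)$. Take $R=C_0\sup_Ir$ with a
large constant $C_0$. Then $\mathcal B_R(v(t))\ge\delta(t)$ on $I$. This follows from
\eqref{localvirial} when $\delta(t)$ is small. Otherwise it follows from the uniform
convergence $\mathcal B_R\to4(A-D)$ on compact sets. At the endpoints of $I$ we have
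$|\mathcal V_R|\lesssim R^2\epsilon$. So $\epsilon|I|\lesssim\epsilon\sup_Ir^2$, uniformly
in $\epsilon$. This contradicts Lemma~\ref{AP}(c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{endpoint}]
By Theorem~\ref{main} and \eqref{sharp}, there are times $t_n\to T_+$ along which $A$ and
$D$ both tend to $G$. So $E(u)=E(W)$. If $\delta\le0$ along $u$, the hypothesis gives
$\delta(u(t))\to0$, and Lemma~\ref{trapped} applies.

Suppose that $\delta>0$, so $D<G$ along $u$. By \eqref{gap2} and Theorem~\ref{main},
$L_G(E)<\infty$ for $E<E(W)$. Thus Lemma~\ref{PS} applies with $b=G$ and $E_*=E(W)$.
Assume that $\delta(u(t))>\delta_0$ at times arbitrarily close to $T_+$. Then there are
$s_n<t_n$, with $s_n\to T_+$, such that $\delta(u(s_n))=\delta_0$ and $\delta\le\delta_0$
on $[s_n,t_n]$. A subsequence of rescalings of $u(s_n+\cdot)$ converges to an almost
periodic solution $v$ with $\delta(v(0))=\delta_0$. The rescaled lengths of $[s_n,t_n]$
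tend to infinity, since otherwise $\delta(v(t))$ would vanish at some finite time. So
$0<\delta(v(t))\le\delta_0$ for $t\ge0$. By Lemma~\ref{trapped}, $v$ is radial about a
point, which contradicts Lemma~\ref{noreturn}.

Hence $\delta(u(t))\le\delta_0$ near $T_+$, and Lemma~\ref{trapped} gives convergence and
symmetry. If $u$ also failed to scatter backward, Lemma~\ref{PS} would make it almost
periodic. Lemma~\ref{noreturn} excludes this.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
If $A(u(t))=G$ at some time, then $E(u)\le E(W)$ forces equality in \eqref{sharp}, and $u$
is a ground state. Otherwise $A(u(t))<G$ throughout the lifespan. Apply
Theorem~\ref{endpoint} to $u$ and to $\overline{u(-t)}$.
\end{proof}

\end{document}
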